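\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Br}{\mathrm{Br}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[An Arithmetic Lefschetz Theorem]{An Arithmetic Lefschetz Theorem and Simply Connected Mordellic Varieties}
\author{Claude}
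\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth affine variety has a closed embedding whose general hyperplane sections are \textit{Mordellic}: they have finitely many points over every finitely generated subring of $\C$. Applied to affine space, this gives explicit smooth Mordellic hypersurfaces of each dimension $n\geq 2$ which are homotopy equivalent to wedges of $n$-spheres. To our knowledge these are the first simply connected varieties for which the finiteness predicted by Lang and Vojta has been proved; the examples of Corvaja--Zannier and Rousseau--Turchet--Wang give finiteness only outside a proper closed subset. We also embed an arbitrary affine variety in a highly connected smooth hypersurface which has only finitely many further integral points. This reduces the conjectural equivalence of Mordellicity and hyperbolicity for affine varieties to the highly connected case. Finally, we prove a uniformity theorem for pencils of hyperplane sections, and we show that over every ring of $S$-integers there are smooth $2$-connected hypersurfaces which violate the integral Hasse principle with no \'etale Brauer--Manin obstruction. All results are unconditional. The Diophantine input is the theorem of Roth and Wirsing.
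\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical finiteness theorems for integral points concern varieties with large fundamental groups: hyperbolic curves, subvarieties of semiabelian varieties, and moduli spaces. The conjectures of Lang and Vojta make no such restriction. In this paper we prove that the topology of an affine variety below the middle dimension is no obstacle to finiteness. We construct a polynomial $F$, which we call a \textit{cascade polynomial}, such that the equation $F=g$ has finitely many integral solutions for \textit{every} $g$ of small degree. Because $g$ is arbitrary, these equations include the general hyperplane sections of the graph of $F$, whose topology is governed by the Lefschetz theorem (Theorem \ref{main}).

\subsection{Scientific Context: Integral Points without Fundamental Groups}

Let $X\subset\A^M$ be a closed subvariety defined over a subfield of $\C$. For a subring $A\subset\C$ we write $X(A):=X(\C)\cap A^M$. We call $X$ \textit{Mordellic} if $X(A)$ is finite for every finitely generated subring $A\subset \C$. This does not depend on the embedding, and it includes finiteness over the ring $\OO_{k,S}$ of $S$-integers of every number field $k$. We call $X$ \textit{Brody hyperbolic} if every holomorphic map $\C\to X(\C)$ is constant. Topological adjectives always refer to $X(\C)$. We use the following form of the conjectures in \cite{Lang} and \cite{Vojta87}.

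\begin{conj}[Lang--Vojta]\label{LV}
An affine variety is Mordellic if and only if it is Brody hyperbolic.
\end{conj}

Hyperbolicity is abundant. By a theorem of Brotbek \cite{Brotbek}, a general sufficiently ample hypersurface in any smooth projective variety is hyperbolic. Conjecture \ref{LV} therefore predicts that every smooth affine variety has an embedding whose general hyperplane sections are Mordellic. Taking the variety to be affine space, it predicts that many simply connected varieties are Mordellic.

Little of this has been accessible. The theorems of Faltings \cite{Faltings} and Vojta \cite{Vojta96} use a map to a semiabelian variety, and on a smooth simply connected variety every such map is constant. Corvaja and Zannier \cite{CZ10} used the Subspace Theorem to give the first smooth simply connected variety, a surface, whose integral points are provably never Zariski dense. Rousseau, Turchet, and Wang \cite{RTW} extended their construction to all dimensions and obtained finiteness outside a proper closed subset. Over function fields there are also projective examples \cite{GRTW}. For rings of $S$-integers, these works leave open the following

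\begin{prob}\label{problem}
Find a smooth simply connected variety of positive dimension which is Mordellic. More generally, given a smooth affine variety, find an embedding whose general hyperplane sections are Mordellic.
\end{prob}

\subsection{Results: Mordellic Hyperplane Sections}

We solve both parts of Problem \ref{problem}. Say that a polynomial has \textit{partial degree at most $e$} if its degree in each variable is at most $e$.

\begin{thm}[Arithmetic Lefschetz Theorem]\label{main}
Fix integers $M,e,\delta\geq1$. There is an explicit polynomial $F\in\Z[z_1,\dots,z_M]$ with the following property. Let $Y\subset\A^M_\C$ be a smooth connected closed subvariety of dimension $n+1\geq2$. Let $V$ be a complex vector space of polynomials of partial degree at most $e$ which contains $1,z_1,\dots,z_M$. For $g\in V$ put $X_g:=Y\cap\{F=g\}$.
\begin{enumerate}
\item For every $g\in V$, the set $X_g$ is Mordellic and Brody hyperbolic.
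\item If $g$ has algebraic coefficients, then for every number field $k$ and every finite set of places $S$, the set $X_g$ has only finitely many $S$-integral points of degree at most $\delta$ over $k$.
\item For $g$ in a dense Zariski open subset of $V$, the scheme $X_g$ is smooth of dimension $n$, and $\pi_i(X_g)\to\pi_i(Y)$ is bijective for $i<n$ and surjective for $i=n$.
\end{enumerate}
\end{thm}

The case of affine space can be written on one line.

\begin{cor}\label{explicit}
Let $n\geq2$. For all $a_1,\dots,a_{n+1},b\in\C$ the hypersurface
$$\sum_{j=1}^{n+2}\ \prod_{i=1}^{n+1}\bigl(z_i^{4j}-j^{4j}\bigr)=a_1z_1+\dots+a_{n+1}z_{n+1}+b$$
is Mordellic. For $(a,b)$ outside a proper Zariski closed subset, and hence for a Zariski dense set of integer vectors $(a,b)$, it is smooth and homotopy equivalent to a wedge of $n$-spheres. In particular it is simply connected.
\end{cor}

The construction also has a relative form, in which the exceptional locus is prescribed.

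\begin{thm}\label{prescribed}
Let $Z$ be an affine variety over a subfield $k\subset\C$, possibly singular or reducible, and let $N\geq1$. Then $Z$ is a closed subvariety of a smooth $N$-connected affine hypersurface $X$ over $k$ with the following two properties. The set $X(A)\setminus Z(A)$ is finite for every finitely generated subring $A\subset\C$, and every non-constant holomorphic map $\C\to X(\C)$ has image in $Z$.
\end{thm}

\subsection{Applications to the Lang--Vojta Conjecture and the Hasse Principle}

Theorem \ref{prescribed} shows that highly connected hypersurfaces already carry the full difficulty of Conjecture \ref{LV}.

\begin{cor}\label{reduction}
Fix $N\geq1$. If either implication of Conjecture \ref{LV} holds for all smooth $N$-connected affine hypersurfaces, then it holds for all affine varieties.
\end{cor}

Theorem \ref{main} shows that Mordellicity imposes no condition on the fundamental group.

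\begin{cor}\label{groups}
The fundamental group of any smooth connected quasi-projective complex variety is the fundamental group of a smooth Mordellic affine surface.
\end{cor}

At the cost of a larger polynomial, the finiteness becomes uniform in a pencil. The conclusion of Theorem \ref{main}(3) holds with any polynomial in place of $F$, so the next result again concerns families of simply connected varieties when $M\geq3$ and $g$ is general.

\begin{thm}\label{uniform}
For each $M\geq1$ there is $F^\sharp\in\Z[z_1,\dots,z_M]$ with the following property. Let $g\in\Qbar[z_1,\dots,z_M]$ have partial degree at most $1$, and fix $k$ and $S$. Then the number of points of $\OO_{k,S}^M$ on the hypersurface $F^\sharp=g+b$ is bounded independently of $b\in\Qbar$, and it is at most $1$ for all but finitely many $b$.
\end{thm}

Our last application concerns the Hasse principle. Poonen \cite{Poonen} showed that the \'etale Brauer--Manin obstruction does not explain all of its failures. For rational points on simply connected varieties the corresponding results are conditional: Sarnak and Wang \cite{SW} treat smooth hypersurfaces assuming Lang's conjecture, and Smeets \cite{Smeets} assumes the $abc$ conjecture. For points over $\Z$, Harpaz \cite{Harpaz} found simply connected surfaces on which the failure is caused by the real place. We prove the integral version of the Sarnak--Wang statement over every ring of $S$-integers, using a single variety.

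\begin{thm}\label{hasse}
Let $n\geq3$ and $\delta\geq1$. There is a smooth $(n-1)$-connected hypersurface $X\subset\A^{n+1}_\Q$, with $X(\Q_v)$ non-compact for every place $v$, which has the following property. For every number field $k$ and finite set of places $S$, there is a hypersurface $\mathcal X\subset\A^{n+1}_\Z$ with $\mathcal X_\Q\cong X$ such that
\begin{enumerate}
\item $\mathcal X(\Z_\ell)\neq\varnothing$ for every prime $\ell$;
\item every adelic point of $X_k$ survives the \'etale Brauer--Manin obstruction;
\item $\mathcal X$ has no $S$-integral point of degree at most $\delta$ over $k$.
\end{enumerate}
\end{thm}

\subsection{Outline and Related Work}

Section 2 collects the published results that we use. In Section 3 we construct cascade polynomials and prove finiteness for them. Section 4 proves Theorems \ref{main} and \ref{prescribed} and their corollaries, and Section 5 proves Theorems \ref{uniform} and \ref{hasse}.

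The idea of playing a product of many factors against a polynomial of lower degree goes back to Thue, Siegel, and Mahler. In several variables it underlies the work of Gy\H{o}ry and Ru on decomposable form inequalities \cite{GR} and that of Corvaja and Zannier on the equation $f_1\cdots f_r=g$ \cite{CZ04}. Levin \cite{Levin09} proved general finiteness criteria for complements of many ample divisors. An equation of product type gives no information where the product vanishes. The terms of a cascade polynomial are arranged so that another product takes over on that locus, whatever $g$ may be. The observation that a general linear perturbation of a polynomial has wedges of spheres as fibers is due to Broughton \cite{Broughton}. Deducing a failure of the Hasse principle from a finiteness statement is the strategy of \cite{SW}. Theorem \ref{uniform} is related to the search for polynomial injections, for which see \cite{Cornelissen} and \cite{PoonenInj}.

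Our results have three limitations. We prove nothing about rational points on projective varieties. Our linear systems are not the complete systems of all polynomials of a given degree, and Mordellicity of a general member of those remains open. Finally, our height bounds inherit the ineffectivity of Roth's theorem.

\section{Diophantine and Topological Preliminaries}

\subsection{Background on Heights}

Let $k$ be a number field and $S$ a finite set of places, always assumed to contain the archimedean ones. For a finite extension $L/k$ write $S_L$ for the places above $S$. We normalize the absolute values $\|\cdot\|_w$ of $L$ so that the product formula holds and $h(x)=\sum_w\log^+\|x\|_w$ is the absolute logarithmic height. An element of $\Qbar$ is \textit{$S$-integral} if it is integral over $\OO_{k,S}$. For $x\in L^\times$, and for $t\in L$ different from $\alpha\in k$, put
$$\nu(x):=\sum_{w\in S_L}\log\|x\|_w,\qquad m(\alpha,t):=\sum_{w\in S_L}\log^+\frac1{\|t-\alpha\|_w}.$$
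Neither depends on $L$. For a tuple $z=(z_1,\dots,z_M)$ we use the height $h(z):=\sum_i h(z_i)$.

By the product formula, non-zero $S$-integral elements $x,y$ satisfy
\begin{equation}\label{H1}
\nu(xy)=\nu(x)+\nu(y),\qquad 0\leq\nu(x)\leq h(x).
\end{equation}
If $G$ is a fixed polynomial of partial degree at most $e$, then the triangle inequality at each place gives
\begin{equation}\label{H2}
h\bigl(b+G(z)\bigr)\leq h(b)+e\,h(z)+O(1),
\end{equation}
with a constant that depends only on $G$.

The next theorem is Roth's theorem when $\delta=1$. For general $\delta$ it is Wirsing's theorem \cite{Wirsing}, in the number field form proved by Vojta \cite{Vojta92}; see also the introduction of \cite{Levin14}. We need $\delta>1$ only for the statements about points of bounded degree.

\begin{thm}[Roth, Wirsing]\label{roth}
Let $\alpha_1,\dots,\alpha_d\in k$ be distinct, and let $\delta\geq1$ and $\varepsilon>0$. Then
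$$\sum_{i=1}^d m(\alpha_i,t)\leq(2\delta+\varepsilon)\,h(t)+O(1)$$
for all $t\in\Qbar\setminus\{\alpha_1,\dots,\alpha_d\}$ with $[k(t):k]\leq\delta$.
\end{thm}

\begin{lem}\label{values}
Let $P\in\Z[T]$ be monic and separable of degree $d$. For all $S$-integral $t$ with $[k(t):k]\leq\delta$ and $P(t)\neq0$,
\begin{equation}\label{H3}
\nu\bigl(P(t)\bigr)\geq\bigl(d-2\delta-\tfrac12\bigr)h(t)-O(1).
\end{equation}
\end{lem}

\begin{proof}
We may replace $k$ by a finite extension containing the roots $\alpha_i$ of $P$, and $S$ by the places above it. Since $t$ is $S$-integral,
$$\sum_{w\in S_L}\log^+\|t-\alpha_i\|_w\geq\sum_{w\in S_L}\log^+\|t\|_w-h(\alpha_i)-\log2=h(t)-O(1).$$
Hence $\nu(t-\alpha_i)\geq h(t)-m(\alpha_i,t)-O(1)$. Sum over $i$ and apply Theorem \ref{roth} with $\varepsilon=\frac12$.
\end{proof}

\subsection{The Function Field Case}

Let $C$ be a smooth connected projective complex curve of genus $\gamma$, let $S\subset C$ be finite, and put $R:=\OO(C\setminus S)$. For $x\in R$ let $h(x)$ be the number of poles of $x$. For $x\neq0$ let $\nu(x)$ be the number of zeros of $x$ outside $S$. Both are counted with multiplicity.

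\begin{lem}\label{function field}
With these definitions, \eqref{H1}, \eqref{H2}, and \eqref{H3} hold for elements of $R$, for any $\delta\geq1$.
\end{lem}

\begin{proof}
The first two are immediate from the fact that a rational function has as many zeros as poles, and from the ultrametric inequality. Inequality \eqref{H3} is trivial for constant $t$. If $t$ is non-constant, then $P(t)$ has $d\,h(t)$ zeros on $C$. Writing $e_p$ for the ramification index of $t$ at $p$, the Riemann--Hurwitz formula shows that the number of these zeros in $S$ is at most
$$\sum_{p\in S}e_p\leq|S|+\sum_{p\in C}(e_p-1)=|S|+2h(t)+2\gamma-2.\qedhere$$
\end{proof}

\subsection{The Lefschetz Theorem}

We use the Lefschetz theorem for non-compact varieties, together with Bertini's theorem.

\begin{thm}[\cite{GM} Part II, \S1.2 and \S5.1; see also \cite{HL}]\label{lefschetz}
Let $U$ be a smooth connected complex variety of dimension $n+1\geq2$, and let $\phi\colon U\to\PP^m$ be a morphism with finite fibers. For $H$ in a dense Zariski open set of hyperplanes, $\phi^{-1}(H)$ is smooth of dimension $n$, and $\pi_i(\phi^{-1}(H))\to\pi_i(U)$ is bijective for $i<n$ and surjective for $i=n$.
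\end{thm}

We also use a standard consequence of transversality. If $Z$ is a closed algebraic subset of codimension at least $c\geq1$ in a smooth variety $W$, then $\pi_i(W\setminus Z)\to\pi_i(W)$ is bijective for $i\leq2c-2$ and surjective for $i=2c-1$.

\section{Cascade Polynomials}

\subsection{Construction and the Height Inequality}

\begin{con}[Cascade Polynomials]\label{cascade}
Fix $M,e,\delta\geq1$. Let $q_1,\dots,q_r$ be polynomials in $z_1,\dots,z_M$ of partial degree at most $e$, over a field of characteristic zero, and let $Z$ be their common zero locus. Extend the list periodically by $q_{j+r}:=q_j$. Put $d_j:=j(e+2\delta+1)$ for $j\geq0$, and for $1\leq j\leq J:=r(M+1)$ put
$$P_j(T):=T^{d_j}-j^{d_j},\qquad F_j(z):=q_j(z)\prod_{i=1}^M P_j(z_i).$$
The \textit{cascade polynomial} of these data is $F:=F_1+\dots+F_J$.
\end{con}

\begin{exmp}\label{basic}
Take $r=1$ and $q_1=1$. Then $Z=\varnothing$ and $F$ has integer coefficients. We call this the \textit{basic} cascade polynomial for $(M,e,\delta)$. If $e=\delta=1$ and $M=n+1$, then $d_j=4j$ and $F$ is the left side of the equation in Corollary \ref{explicit}.
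\end{exmp}

\begin{lem}\label{nonvanishing}
Let $z\notin Z$ be a point with coordinates in any extension of the ground field. Then $F_j(z)\neq0$ for some $j$. Let $j$ be the largest such index, let $g$ have partial degree at most $e$, and put $b:=F(z)-g(z)$. Then
$$F_j(z)=b+G_j(z),$$
where $G_j:=g-\sum_{i<j}F_i$ has partial degree at most $d_{j-1}+e$.
\end{lem}

\begin{proof}
The complex roots of $P_j$ have absolute value $j$, so the $P_j$ are pairwise coprime in $\Q[T]$. Each coordinate $z_i$ is therefore a root of at most one of them, and $\prod_iP_j(z_i)$ vanishes for at most $M$ indices $j$. Since $z\notin Z$, we have $q_j(z)\neq0$ for at least $M+1$ indices $j\leq J$. This proves the first claim. The second holds because $F_i(z)=0$ for $i>j$ and $F_i$ has partial degree at most $d_i+e$.
\end{proof}

The gap between $d_j$ and $d_{j-1}$ was chosen to exceed the loss in Roth's theorem. This gives the inequality on which the paper rests.

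\begin{prop}\label{height}
Let $F$ be a cascade polynomial, and let $g$ have partial degree at most $e$. Then
$$h(z)\leq2\,h\bigl(F(z)-g(z)\bigr)+O(1)$$
in each of the following two settings, with a constant independent of $z$.
\begin{enumerate}
\item The $q_j$ and $g$ have algebraic coefficients, $k$ and $S$ are fixed, and $z\notin Z$ is an $S$-integral point of degree at most $\delta$ over $k$.
\item The $q_j$ and $g$ have coefficients in $R=\OO(C\setminus S)$, and $z\in R^M$ is not a common zero of the $q_j$.
\end{enumerate}
In setting $(1)$, the equation $F=g$ has only finitely many such solutions $z$.
\end{prop}

\begin{proof}
In setting $(1)$, enlarge $k$ and $S$ so that all coefficients lie in $\OO_{k,S}$. Let $j$ and $b$ be as in Lemma \ref{nonvanishing}. The factors $q_j(z)$ and $P_j(z_i)$ of $F_j(z)$ are integral and non-zero. By \eqref{H1} and \eqref{H3},
$$h\bigl(F_j(z)\bigr)\geq\nu\bigl(F_j(z)\bigr)\geq\sum_{i=1}^M\nu\bigl(P_j(z_i)\bigr)\geq\bigl(d_j-2\delta-\tfrac12\bigr)h(z)-O(1).$$
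By Lemma \ref{nonvanishing} and \eqref{H2},
$$h\bigl(F_j(z)\bigr)\leq h(b)+(d_{j-1}+e)\,h(z)+O(1).$$
Since $d_j-2\delta-\frac12=d_{j-1}+e+\frac12$, we get $\frac12h(z)\leq h(b)+O(1)$. There are finitely many possible $j$, so the constant is uniform. The last assertion follows from Northcott's theorem.
\end{proof}

\subsection{Finitely Generated Rings}

We combine the two settings of Proposition \ref{height} by specialization. The only point requiring care is that a solution outside $Z$ may specialize into $Z$.

\begin{prop}\label{fg}
Let $F$ be a cascade polynomial over $\C$, let $g\in\C[z_1,\dots,z_M]$ have partial degree at most $e$, and let $A\subset\C$ be a finitely generated subring. Then
$$\Sigma:=\{z\in A^M\mid F(z)=g(z),\ z\notin Z\}$$
is finite.
\end{prop}

\begin{proof}
Enlarge $A$ to contain the coefficients of $g$ and of the $q_j$. Let $K$ be its fraction field, and let $k_0$ be the algebraic closure of $\Q$ in $K$, which is a number field.

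We first show that the coordinates of the points of $\Sigma$ span a finite-dimensional $\Q$-subspace of $A_\Q:=A\otimes\Q$. This is clear if $K=k_0$. Otherwise let $B$ be the normalization of $\operatorname{Spec}A_\Q$, a geometrically integral $k_0$-variety of dimension $s\geq1$. Choose a normal projective compactification $\overline B\subset\PP^m_{k_0}$, and let $D$ be the sum of the prime divisors contained in $\overline B\setminus B$. Intersect $\overline B_\C$ with $s-1$ hyperplanes whose coefficients are algebraically independent over $k_0$. By Bertini's theorem the result is a smooth connected curve $C$. It is contained in no proper closed subset of $\overline B$ defined over $k_0$, and it misses every such subset of codimension at least $2$.

Restriction to $C$ is therefore an embedding of fields $K\hookrightarrow\C(C)$. It takes $A$ into $\OO(C\setminus S)$, where $S:=C\setminus B_\C$. For $x\in K^\times$, the curve $C$ misses both the singular locus of $\overline B$ and the intersection of the zero and polar divisors of $x$. Hence $h(x|_C)$ is the degree of the polar divisor of $x$ on $\overline B$. By Proposition \ref{height}(2), this degree is bounded by some integer $c$ as $x$ runs over the coordinates of the points of $\Sigma$. These coordinates have poles only along $D$. So they lie in the finite-dimensional space $H^0(\overline B,\OO(cD))$, as claimed.

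It follows that the elements
$$q_l(z)\,(z_i-z_i'),\qquad z,z'\in\Sigma,\quad1\leq l\leq r,\quad1\leq i\leq M,$$
also span a finite-dimensional $\Q$-subspace $W\subset A_\Q$. By the Nullstellensatz, each non-zero element of $A_\Q$ survives under some ring homomorphism to $\Qbar$. So there are finitely many homomorphisms $\varphi_1,\dots,\varphi_N\colon A_\Q\to\Qbar$ which are jointly injective on $W$.

For $z\in\Sigma$ let $I(z)$ be the set of $\mu$ such that $\varphi_\mu(q_l(z))\neq0$ for some $l$. Each $\varphi_\mu(A)$ lies in a ring of $S$-integers of a number field, and $\varphi_\mu(F)$ is the cascade polynomial of the $\varphi_\mu(q_l)$. By Proposition \ref{height}(1), the datum
$$\bigl(I(z),\ (\varphi_\mu(z))_{\mu\in I(z)}\bigr)$$
takes only finitely many values on $\Sigma$. It remains to see that this datum determines $z$. Given $z\neq z'$ in $\Sigma$, choose $l$ and $i$ with $q_l(z)(z_i-z_i')\neq0$, and choose $\mu$ such that $\varphi_\mu$ does not kill this element of $W$. Then $\mu\in I(z)$ and $\varphi_\mu(z)\neq\varphi_\mu(z')$, so $z$ and $z'$ have different data.
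\end{proof}

\subsection{Entire Curves}

Replacing Roth's theorem by Nevanlinna's gives the analytic counterpart. We use the notation and the two main theorems of \cite[Chapters 1--2]{Hayman}.

\begin{prop}\label{entire}
With $F$ and $g$ as in Proposition \ref{fg}, every non-constant holomorphic map $z\colon\C\to\{F=g\}$ has image in $Z$.
\end{prop}

\begin{proof}
Suppose not. Lemma \ref{nonvanishing}, applied in the field of meromorphic functions, gives $j$ with $F_j(z)=G_j(z)\not\equiv0$. Put $T(\rho):=\sum_iT(\rho,z_i)$, which tends to infinity with $\rho$. Apply the Second Main Theorem to each non-constant $z_i$ and the roots of $P_j$. Since $q_j(z)$ is entire, we obtain
$$N\bigl(\rho,1/F_j(z)\bigr)\geq\sum_iN\bigl(\rho,1/P_j(z_i)\bigr)\geq\bigl(d_j-\tfrac52\bigr)T(\rho)-O(1)$$
for all $\rho\geq1$ outside a set of finite measure. By the First Main Theorem, the left side is at most
$$T(\rho,G_j(z))+O(1)\leq(d_{j-1}+e)\,T(\rho)+O(1).$$
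This contradicts $d_j\geq d_{j-1}+e+3$.
\end{proof}

\section{Mordellic Hyperplane Sections}

\subsection{The Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ be the basic cascade polynomial for $(M,e,\delta)$, so that $Z=\varnothing$. The set $X_g$ is contained in $\{F=g\}$. Hence $(1)$ follows from Propositions \ref{fg} and \ref{entire}, and $(2)$ from Proposition \ref{height}.

For $(3)$, choose a basis $g_1,\dots,g_m$ of $V$ and consider
$$\phi:=[F:g_1:\dots:g_m]\colon Y\to\PP^m.$$
Since $V$ contains $1,z_1,\dots,z_M$, this is an injective morphism. The hyperplanes whose first coefficient is non-zero form a dense open set, which we identify with $V$, and their preimages are the $X_g$. Now apply Theorem \ref{lefschetz}. This paragraph uses nothing about $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{explicit}]
Take $Y=\A^{n+1}$ and $e=\delta=1$, and let $V$ be the space of affine-linear functions. By Example \ref{basic}, the hypersurfaces in question are the $X_g$. They are Mordellic, and the general one is smooth and $(n-1)$-connected. A smooth affine $n$-fold has the homotopy type of a CW complex of dimension at most $n$ \cite{AF}, so its homology vanishes above degree $n$ and is free in degree $n$. The theorems of Hurewicz and Whitehead then show that the general $X_g$ is homotopy equivalent to a wedge of $n$-spheres.
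\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
By Jouanolou's lemma \cite{Jouanolou}, a smooth quasi-projective variety is the base of an affine space bundle whose total space is affine. So the group is the fundamental group of a smooth affine variety, which we may take to have dimension at least $3$ by multiplying with $\A^3$. By Theorem \ref{lefschetz}, cutting with general hyperplanes produces a smooth affine threefold $Y$ with the same fundamental group. Apply Theorem \ref{main} to $Y$.
\end{proof}

\subsection{Prescribing the Exceptional Locus}

\begin{proof}[Proof of Theorem \ref{prescribed}]
Embed $Z$ in $\A^m$. Put $c:=m+N+2$ and $M:=m+c$, and identify $Z$ with $Z\times\{0\}\subset\A^M$. Choose equations $q_1,\dots,q_r$ for $Z$ over $k$ which include the last $c$ coordinates. Let $e$ exceed all of their partial degrees, and let $F$ be the resulting cascade polynomial with $\delta=1$.

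Consider the linear system spanned by $F$, the $q_l$, and the $z_iq_l$. All of these vanish on $Z$. On $U:=\A^M\setminus Z$ they define a morphism to projective space, and this morphism is injective because $z_i=z_iq_l/q_l$ wherever $q_l\neq0$. A general member of the system has the form $X=\{F=g\}$ with $g$ of partial degree at most $e$. It has the two required properties by Propositions \ref{fg} and \ref{entire}.

By Theorem \ref{lefschetz}, $X\setminus Z$ is smooth for general $X$. The system contains the last $c$ coordinates, so being singular at a given point of $Z$ imposes at least $c$ independent linear conditions on its members. Since $c>\dim Z$, the general member is smooth along $Z$ as well.

Finally, $Z$ has codimension at least $c$ in $\A^M$, so $U$ is $(2c-2)$-connected. Theorem \ref{lefschetz} gives $\pi_i(X\setminus Z)\cong\pi_i(U)$ for $i\leq M-2$. Also $Z$ has codimension at least $c-1$ in $X$, so $\pi_i(X\setminus Z)\to\pi_i(X)$ is surjective for $i\leq2c-3$. All three ranges include $i\leq N$, so $X$ is $N$-connected. The members defined over $k$ are Zariski dense in the system, so we may choose $X$ over $k$.
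\end{proof}

\begin{proof}[Proof of Corollary \ref{reduction}]
Given $Z$, take $X$ as in Theorem \ref{prescribed}. Then $X$ is Mordellic if and only if $Z$ is, and $X$ is Brody hyperbolic if and only if $Z$ is.
\end{proof}

\section{Applications: Uniformity and the Hasse Principle}

\subsection{Uniformity in a Pencil}

To compare two points on the same hypersurface we use a second cascade, this time made of powers. It requires one more consequence of Roth's theorem.

\begin{lem}\label{powers}
Fix $k$, $S$, and $N\geq3$. For all $x,y\in\OO_{k,S}$ with $x^N\neq y^N$,
$$h(x^N-y^N)\geq(N-3)\max\{h(x),h(y)\}-O(1).$$
\end{lem}

\begin{proof}
We may assume that $y\neq0$ and that $k$ contains the $N$-th roots of unity. Put $t:=x/y$ and $H:=\sum_{v\in S}\log\max\{1,\|x\|_v,\|y\|_v\}$. Then $h(x)$, $h(y)$, and $h(t)$ are all at most $H$. For $v\in S$ put $\lambda_v:=\sum_{\zeta^N=1}\log^+\|t-\zeta\|_v^{-1}$. Writing $x^N-y^N=y^N\prod_\zeta(t-\zeta)$ and using $\log^+\|t-\zeta\|_v\geq\log^+\|t\|_v-O(1)$, we get
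$$\log\|x^N-y^N\|_v\geq N\log\max\{\|x\|_v,\|y\|_v\}-\lambda_v-O(1).$$
Since $\lambda_v\geq0$, the same inequality holds with both logarithms replaced by $\log^+$. Sum over $v\in S$. Theorem \ref{roth} gives $\sum_v\lambda_v\leq3h(t)+O(1)$, and so $h(x^N-y^N)\geq(N-3)H-O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $F$ be the basic cascade polynomial for $(M,1,1)$, which has partial degree $D:=4(M+1)$. List the polynomials $F+u$ and $F+u+1$, for $u\in\{0,z_1,\dots,z_M\}$, as $E_1,\dots,E_{2M+2}$. By Proposition \ref{height},
\begin{equation}\label{E}
h(z)\leq2h\bigl(E_l(z)\bigr)+O(1)\qquad\text{for all }z\in\OO_{k,S}^M\text{ and all }l.
\end{equation}
Define $N_0:=1$ and $N_l:=4DN_{l-1}+4$, and set $F^\sharp:=\sum_lE_l^{N_l}$.

It suffices to show that there are only finitely many pairs $z\neq z'$ in $\OO_{k,S}^M$ at which $F^\sharp-g$ takes the same value. By Northcott's theorem, it is enough to bound $\eta:=h(z)+h(z')$ for such pairs.

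Suppose first that $\Delta_l:=E_l(z)^{N_l}-E_l(z')^{N_l}$ is non-zero for some $l$, and take the largest such $l$. Then
$$\Delta_l=g(z)-g(z')-\sum_{i<l}\Delta_i.$$
The right side is a polynomial in $(z,z')$ of partial degree at most $DN_{l-1}$, so $h(\Delta_l)\leq DN_{l-1}\eta+O(1)$ by \eqref{H2}. On the other hand, Lemma \ref{powers} and \eqref{E} give
$$h(\Delta_l)\geq\frac{N_l-3}4\,\eta-O(1)=\Bigl(DN_{l-1}+\frac14\Bigr)\eta-O(1).$$
Hence $\eta$ is bounded.

Now suppose that all $\Delta_l$ vanish. Since $z\neq z'$, one of the polynomials $F+u$ takes different values $x$ and $y$ at $z$ and $z'$. The vanishing of the two corresponding $\Delta_l$ gives $x=\zeta y$ and $x+1=\zeta'(y+1)$, for roots of unity $\zeta,\zeta'\neq1$ of bounded order. Then $(\zeta-\zeta')y=\zeta'-1\neq0$. So $x$ and $y$ lie in a fixed finite set, and $\eta$ is bounded by \eqref{E}.
\end{proof}

\subsection{Failure of the Integral Hasse Principle}

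Once the integral points are finite in number, a single congruence condition removes all of them. Geometrically, we take the affine blowup of an integral model at one closed point, which leaves the generic fiber unchanged.

\begin{proof}[Proof of Theorem \ref{hasse}]
Put $M:=n+1$ and let $F$ be the basic cascade polynomial for $(M,1,\delta)$. Apply Theorem \ref{main} with $Y=\A^M$ and with $V$ the space of functions $a\cdot z+b$. The map $(a,u)\mapsto(a,F(u)-a\cdot u)$ from $\A^{2M}$ to $V$ is dominant, and $\Z^{2M}$ is Zariski dense in its source. So we can choose $a,u\in\Z^M$ and $b:=F(u)-a\cdot u$ such that
$$f:=F-a\cdot z-b$$
defines a smooth $(n-1)$-connected hypersurface $X$. It contains the integer point $u$.

To see that $X(\Q_v)$ is non-compact, set $z_2=1/\tau$ and $z_3=\dots=z_M=0$. Then $\tau^{d_J}f$ is a polynomial in $z_1$ and $\tau$. At $\tau=0$ it equals $P_J(0)^{M-2}P_J(z_1)$, which has a simple zero at $z_1=J$. The implicit function theorem gives a point of $X(\Q_v)$ with $z_2=1/\tau$ for every small $\tau\neq0$.

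Now fix $k$ and $S$. By Theorem \ref{main}(2), the set $\Sigma$ of $S$-integral points of $X$ of degree at most $\delta$ over $k$ is finite. For all large primes $p$, the reduction of $\{f=0\}$ modulo $p$ is smooth and geometrically integral, and by the Lang--Weil estimate it has more than $|\Sigma|$ points over $\mathbb F_p$. Fix such a $p$ lying below no place of $S$. For each $z\in\Sigma$, the vectors $w\in\Z^M$ for which $(z-w)/p$ is $S$-integral lie in at most one residue class modulo $p$. Hence there is $w\in\Z^M$ with $f(w)\equiv0\pmod p$ such that $(z-w)/p$ is not $S$-integral for any $z\in\Sigma$. Define
$$\mathcal X:=\{f(w+pz)=0\}\subset\A^M_\Z.$$
Then $\mathcal X_\Q\cong X$, and $(3)$ holds by the choice of $w$. For $\ell\neq p$, the point $(u-w)/p$ lies in $\mathcal X(\Z_\ell)$. By Hensel's lemma $f$ has a zero in $w+p\Z_p^M$, so $\mathcal X(\Z_p)\neq\varnothing$. This proves $(1)$.

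It remains to prove $(2)$. Since $X$ is $2$-connected, the comparison theorem gives $H^i(X_{\Qbar},\mu_m)=0$ for $i=1,2$ and all $m$. By the Hochschild--Serre spectral sequence, $H^2(k,\mu_m)\to H^2(X_k,\mu_m)$ is surjective. The group $\Br(X_k)$ is torsion because $X$ is smooth, so the Kummer sequence shows that $\Br(k)\to\Br(X_k)$ is surjective. By global reciprocity, every adelic point is orthogonal to $\Br(X_k)$.

Finally, let $G$ be a finite \'etale $k$-group. Since $X$ is geometrically simply connected, every $G$-torsor over $X_k$ is pulled back from $\operatorname{Spec}k$. One of its twists therefore has a section over $X_k$. Every adelic point of $X_k$ lifts along this section, and by functoriality the lift is orthogonal to the Brauer group of the twist. So every adelic point survives the \'etale Brauer--Manin obstruction.
\end{proof}

\end{document}
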